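\documentclass[11pt, letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage{enumitem} \setlist[enumerate]{label={\upshape(\roman*)}}

\newcommand{\ZZ}{\mathbf Z}
\newcommand{\RR}{\mathbf R}
\newcommand{\FF}{\mathbf F}
\newcommand{\D}{\mathbf D}
\newcommand{\M}{\mathbf M}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathfrak I}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\coker}{coker}

\theoremstyle{plain}
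\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\title{Newton slopes of \'etale covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be an algebraically closed field of odd characteristic $p$ and $X$ a smooth projective
curve over $k$ of genus at least two. We prove that every $p$-divisible group over $k$ is an
isogeny factor of the $p$-divisible group of the Jacobian of a finite \'etale solvable cover
of $X$. This establishes the analogue for $p$-divisible groups of a conjecture of Bogomolov and
Tschinkel, and strengthens Raynaud's theorem that $X$ has a non-ordinary \'etale cover.
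\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $k$ be an algebraically closed field of characteristic $p>2$ and $X$ a smooth, projective
and connected curve over $k$ of genus at least $2$. By a {\em cover} of $X$ we mean a connected
finite \'etale cover, and we call it {\em solvable} if its Galois closure has solvable group.
For a cover $Y$ with Jacobian $J_Y$, the isogeny class of the $p$-divisible group
$J_Y[p^\infty]$ is determined by its {\em slopes}, a multiset of rational numbers in $[0,1]$.
Our aim is to determine which slopes occur when $X$ is fixed and $Y$ varies.

When $k=\overline{\FF}_p$ there is a predicted answer. Bogomolov and Tschinkel \cite{BT}
conjecture that every curve over $\overline{\FF}_p$ is dominated by some cover of $X$, and they
prove this for hyperelliptic $X$ (at least when $p\ge5$). As every abelian variety is a quotient
of a Jacobian, their conjecture implies that every abelian variety over $\overline{\FF}_p$ is an
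isogeny factor of some $J_Y$, and hence that every $p$-divisible group is an isogeny factor of
some $J_Y[p^\infty]$. Their method starts from a map of $X$ to a special orbifold, which a general
curve does not have.

For arbitrary $X$ much less was known. All abelian covers of the generic curve are ordinary
\cite{Zhang}, so it is not obvious that any slope other than $0$ and $1$ must occur. Raynaud
\cite{Raynaud2} proved that one does: every $X$ has a non-ordinary solvable cover. His argument
does not identify the new slopes. To our knowledge it was not known, for general $X$, that any
prescribed slope in $(0,1)$ occurs. For covers of $p$-power degree, Booher and Pries \cite{BP}
point out that the possible Newton polygons are unknown already in degree $p$, and Cais and Ulmer
\cite{CU} constrain the $p$-torsion group schemes in that case. Cais and Lewis \cite{CL} prove that
in an \'etale $\ZZ_p$-tower the new slopes at level $n$ are eventually affine functions of
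$p^{-n}$, without determining these functions. If the curve is not required to cover $X$, then
realization is easier; see for example \cite{PU}.

We prove the prediction for $p$-divisible groups for every $X$, over every $k$.

\begin{thmx}\label{thmA}
Every rational number in $[0,1]$ occurs, with arbitrarily large multiplicity, as a slope of the
Jacobian of a solvable cover of $X$.
\end{thmx}

\begin{cor}\label{corA}
For every $p$-divisible group $\mathscr G$ over $k$, there is a Galois cover $Y\to X$ with solvable
group such that $\mathscr G$ is an isogeny factor of $J_Y[p^\infty]$.
\end{cor}

In particular this applies to the generic curve, about which the conjecture of Bogomolov and
Tschinkel says nothing. The first step of the proof is a refinement of Raynaud's theorem.

\begin{thmx}\label{thmB}
There is a solvable cover $Y\to X$ for which the kernel of Frobenius on $H^1(Y,\cO_Y)$ is not
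contained in its image. In other words, Frobenius has a nilpotent Jordan block of size one.
\end{thmx}

We outline the method. By a theorem of Cais \cite{Cais}, which builds on work of Nakajima
\cite{Nakajima}, the local--local Dieudonn\'e modules in an \'etale $\ZZ_p^s$-tower over $Y$ form a
deformation over $W(k)[\![T_1,\dots,T_s]\!]$ of the local--local Dieudonn\'e module of $Y$. After
passing to a cyclic cover that has the same local--local part, we construct towers in which this
deformation begins with the monomial $T_1\cdots T_s$, for any large even $s$, with a sufficiently
general coefficient (Proposition \ref{deform}). The lower terms vanish because they are not
invariant under the cyclic group, as in Stickelberger's congruence for Gauss sums. The leading
term is a higher obstruction to deforming sections of a vector bundle, in the sense of Green and
Lazarsfeld \cite{GL}, and we express it by Szeg\H{o} kernels as Polishchuk \cite{Polishchuk} does
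for triple Massey products. Specializing at roots of unity perturbs Frobenius by a term of any
prescribed positive valuation in $\ZZ[1/p]$. Two such perturbations, applied to the Jordan block
of Theorem \ref{thmB}, produce any rational slope.

\begin{remark}
We do not prove the conjecture of Bogomolov and Tschinkel itself, as our factors of
$J_Y[p^\infty]$ need not come from abelian subvarieties. The hypothesis $p>2$ is used in
Propositions \ref{span} and \ref{deform}, and the case $p=2$ is left open.
\end{remark}

\section{Preliminaries}

All curves are smooth, projective, connected and of genus at least $2$, unless stated otherwise.
We write $W:=W(k)$, with Frobenius $\sigma$, and we normalize $p$-adic valuations by $v(p)=1$.
A bar denotes reduction to the residue field.

\subsection{Iwasawa--Dieudonn\'e modules}

Let $Y$ be a curve of genus $g$ and $p$-rank $g-d$, and let $\D(Y)$ be the Dieudonn\'e module of
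the local--local part of $J_Y[p^\infty]$. It is free of rank $2d$ over $W$. By
\cite[Corollary 5.11]{Oda}, the quotient $\D(Y)/V\D(Y)$ is naturally the part of $H^1(Y,\cO_Y)$
on which Frobenius is nilpotent.

For $\Gamma\simeq\ZZ_p^b$ with $b\ge0$, a {\em $\Gamma$-tower} over $Y$ is a connected
pro-\'etale Galois cover with group $\Gamma$. We write $Y_U$ for the layer attached to an open
subgroup $U$, and let $\sigma$ act trivially on $\Gamma$.

\begin{thm}[{Cais \cite[Theorem B (i)]{Cais}}]\label{free}
The $W[\![\Gamma]\!]$-module $\M:=\varprojlim_U\D(Y_U)$ is free of rank $2d$, and the projections
induce isomorphisms $W[\Gamma/U]\otimes\M\simeq\D(Y_U)$ compatible with $F$ and $V$.
\end{thm}

We describe such modules by matrices, as in \cite{Norman}. Choose $e_1,\dots,e_d\in\M$ lifting a
basis of $\D(Y)/V\D(Y)$ and $f_{d+1},\dots,f_{2d}\in\M$ lifting a basis of $\D(Y)/F\D(Y)$, and put
\begin{equation}\label{bases}
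 f_i:=Fe_i\quad(i\le d),\qquad e_i:=Vf_i\quad(i>d).
\end{equation}
By Nakayama's lemma, $(e_i)$ and $(f_i)$ are both bases of $\M$.

\begin{defn}
Given bases satisfying \eqref{bases}, the {\em structure matrix} $\ba=(a_{ij})$ is defined by
$f_i=\sum_j a_{ij}e_j$. We write $\ba_{11},\ba_{12},\dots$ for its $d\times d$ blocks. Let $\K$
be the space of row vectors $x\in k^d$ with $x\bar\ba_{11}=0$, and $\K'$ the space of column vectors
$y$ with $\bar\ba_{11}y=0$. For any matrix $\bc$ of the same size as $\ba$, we write $[\bc]$ for
the bilinear form $(x,y)\mapsto x\bar\bc_{11}y$ on $\K\times\K'$.

A {\em minor function} is a function of a bilinear form $C$ on $\K\times\K'$ of the shape
$C\mapsto\det\big(C_0+(C(x_i,y_j))_{i,j}\big)$, where $C_0$ is a square matrix over $k$ (possibly
empty), and the $x_i\in\K$ and the $y_j\in\K'$ are linearly independent.
\end{defn}

The module $\M/V\M$ is free over $k[\![\Gamma]\!]$ on $e_1,\dots,e_d$, and $F$ acts on it through
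$\ba_{11}$. We use the same terminology for specializations of $\M$.

\subsection{Slopes and elementary divisors}\label{slopes}

Fix a rational number $\mu$ with $0<\mu\le 1/2$. Let $\zeta$ be a root of unity of $p$-power order,
and extend $\sigma$ to $E:=W[\zeta][1/p]$ by fixing $\zeta$. The twisted polynomial ring $E[F]$,
with $Fb=\sigma(b)F$, has a division ring of fractions $\mathcal Q$. It carries two valuations
\[
 v_\pm\Big(\sum b_iF^i\Big):=\min_i\big(v(b_i)+i\mu\pm i\eps\big)\in\RR\oplus\ZZ\eps,
\]
where $\eps$ is a positive infinitesimal. Their valuation rings $\cO_\pm$ have residue field $k$,
and both $F$ and $V:=pF^{-1}$ have positive value.

By repeatedly pivoting on an entry of least value, a square matrix over $\cO_\pm$ can be
diagonalized by invertible row and column operations. We call the values of the diagonal entries
its {\em $v_\pm$-elementary divisors}. They do not depend on the choices and do not change when
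$\zeta$ is enlarged. Those smaller than $1$ depend only on the matrix modulo $p$. Their sum is
the value $v_\pm\det$ of the Dieudonn\'e determinant \cite{Dieudonne}. For a structure matrix $\ba$
over $W[\zeta]$, put
\[
 R(\ba):=\diag(F,1)-\diag(1,V)\,\ba,
\]
where the diagonal blocks have size $d$.

\begin{lem}\label{mult}
The multiplicity over $E$ of the slope $\mu$ in the isocrystal defined by $\ba$ is minus the
coefficient of $\eps$ in $v_+\det R(\ba)+v_-\det R(\ba)$.
\end{lem}

\begin{proof}
The matrix of $F$ is $\Phi:=\diag(1,p)\ba$, and $R(\ba)=\diag(1,F^{-1})(F-\Phi)$. The first factor
contributes nothing to the coefficient of $\eps$. A change of basis $P$ replaces $F-\Phi$ by
$\sigma(P)(F-\Phi)P^{-1}$, which does not change $v_\pm\det$. After adjoining a $\sigma$-fixed
root of a uniformizer, we may assume by the Dieudonn\'e--Manin theorem \cite[\S14.6]{Kedlaya} that
$\Phi$ is diagonal. Then $v_\pm\det(F-\Phi)=\sum_i\min(\mu\pm\eps,\lambda_i)$, where the
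$\lambda_i$ are the slopes, and the lemma follows.
\end{proof}

\begin{lem}\label{perturb}
Let $t\in\ZZ_p[\zeta]$ have valuation $\nu\in(0,\infty)$, and let $\rho_i^\pm$ be the
$v_\pm$-elementary divisors of $R(\ba)$. For each sign there is a minor function $\Pi_\pm$ such that
\[
 v_\pm\det R(\ba+t\bc)=\sum\nolimits_i\min(\rho_i^\pm,\nu)
\]
for every matrix $\bc$ over $W[\zeta]$ with $\Pi_\pm([\bc])\ne0$.
\end{lem}

\begin{proof}
Write $PR(\ba)Q=\diag(r_i)$ with $P,Q$ invertible over $\cO_\pm$, and let $I$ be the set of $i$
with $v_\pm(r_i)\ge\nu$. As $t$ is central,
$PR(\ba+t\bc)Q=\diag(r_i)-tP\diag(1,V)\bc Q$. Divide row $i$ on the left by $r_i$ if $i\notin I$,
and by $t$ if $i\in I$. The result is integral, and it is invertible precisely when the $I\times I$
block
\[
 \diag\big(\overline{r_i/t}\big)_{i\in I}-\big(\bar P\diag(1,0)\,\bar\bc\,\bar Q\big)_{I\times I}
\]
is invertible over $k$. The rows of $\bar P$ and columns of $\bar Q$ indexed by $I$ lie in the left
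and right kernels of
\begin{equation}\label{Rbar}
 \overline{R(\ba)}=\begin{pmatrix}-\bar\ba_{11}&-\bar\ba_{12}\\0&1\end{pmatrix}.
\end{equation}
These kernels consist of the vectors $(x,x\bar\ba_{12})$ with $x\in\K$ and $\binom y0$ with
$y\in\K'$. So up to sign the determinant of the block is a minor function of $[\bc]$.
\end{proof}

\subsection{Locally exact differentials}

Let $Y$ be a curve with canonical bundle $\omega$, Jacobian $J$ and absolute Frobenius $\Fr$.
For a vector bundle $\E$ we put $\E^D:=\E^\vee\otimes\omega$. The bundles
$B_1:=\Fr_*\cO_Y/\cO_Y$, $B_2:=\Fr_*B_1$ and $\B:=\Fr^2_*\cO_Y/\cO_Y$ have Euler characteristic
zero, commute with \'etale pullback, and form an exact sequence
\begin{equation}\label{ext}
 0\longrightarrow B_1\longrightarrow\B\longrightarrow B_2\longrightarrow0.
\end{equation}
The groups $H^0(B_i)$ and $H^1(B_i)$ are the kernel and cokernel of Frobenius on $H^1(\cO_Y)$, and
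the connecting map
\[
 \delta_Y:H^0(Y,B_2)\longrightarrow H^1(Y,B_1)
\]
of \eqref{ext} is the natural map from this kernel to this cokernel. Thus Theorem \ref{thmB} asks
for a cover with $\delta_Y\ne0$. We use the following known facts.

\begin{thm}\label{facts}\leavevmode
\begin{enumerate}
\item \textup{(Raynaud \cite[\S4.1]{Raynaud1})} There is a perfect alternating pairing
$B_1\otimes B_1\to\omega$. The bundle $\Fr^*B_1$ is filtered with quotients
$\omega,\omega^2,\dots,\omega^{p-1}$. The set of $L\in J$ with $H^0(B_1\otimes L)\ne0$ is the
support of an effective divisor $\Theta$, algebraically equivalent to $p-1$ times the classical
theta divisor.
\item \textup{(Joshi \cite{Joshi}, Sun \cite{Sun})} The bundles $B_1$ and $B_2$ are stable.
\item \textup{(Raynaud \cite{Raynaud2})} The curve $Y$ has a non-ordinary solvable cover.
\end{enumerate}
\end{thm}

Composing the pairing with the Cartier operator gives a perfect alternating pairing
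$B_2\otimes B_2\to\omega$. Thus $H^1(B_i)$ is dual to $H^0(B_i)$, and we may speak of
{\em symmetric} maps $H^0(B_i)\to H^1(B_i)$. Let $\Xi\subset J$ be the reduced divisor of those $L$
with $L\in\Theta$ or $L^p\in\Theta$. It is stable under inversion, and for $L\notin\Xi$ the twists by
$L$ of $B_1$, $B_2$, $\B$ and $\B^D$ have no cohomology.

\begin{lem}\label{nonsplit}
The sequence \eqref{ext} does not split.
\end{lem}

\begin{proof}
The dual of a splitting is a nonzero map $B_1\simeq B_1^D\to\B^D\subset\Fr^2_*\omega$, which is
adjoint to a nonzero map $\Fr^{2*}B_1\to\omega$. But $\Fr^{2*}B_1$ is filtered with quotients
$\omega^{pi}$ for $i\ge1$, all of larger degree than $\omega$.
\end{proof}

\begin{defn}
A curve is {\em admissible} if it is non-ordinary and has gonality greater than $2p-2$.
\end{defn}

Both conditions are inherited by covers. The growth of gonality used in the next proof is a simple
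case of a phenomenon exploited by Tamagawa \cite{Tamagawa}.

\begin{lem}\label{adm}
Every curve has an admissible solvable cover. If $Y$ is admissible, then no component of $\Xi$ is a
translate of an abelian subvariety.
\end{lem}

\begin{proof}
Take a non-ordinary solvable cover, and let $Y$ be a $(\ZZ/\ell)^3$-cover of it, with $\ell$ a large
prime. Suppose that $Y$ has a nonconstant function of degree at most $2p-2$. Its conjugates generate
a subfield of index less than $\ell$, on which $(\ZZ/\ell)^3$ therefore acts faithfully. At most
$2p-2$ conjugates are needed to generate this subfield, so Castelnuovo's inequality bounds its genus
in terms of $p$. The group cannot act faithfully in genus $0$ or $1$, and in higher genus we
contradict the Hurwitz bound for groups of order prime to $p$. So $Y$ is admissible.

Now let $Y$ be admissible. It suffices to treat a component $Z$ of $\Theta$. If $Z$ is a fiber of a
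quotient map from $J$ to an elliptic curve $E_0$, let $e$ be the degree of the induced map
$Y\to E_0$. On pulling back along the dual map $E_0\to J$, the divisors $Z$ and $\Theta$ acquire
degrees $e^2$ and $(p-1)e$. As $\Theta-Z$ is effective it is nef, so $e\le p-1$. Then $Y$ has
gonality at most $2p-2$, a contradiction.
\end{proof}

\subsection{Polarization of polynomials}

Let $\Pi$ be a polynomial function of degree at most $n$ on a $k$-vector space, and let
$\Pi^{\rm pol}(C_1,\dots,C_n)$ be the coefficient of $t_1\cdots t_n$ in $\Pi(\sum t_jC_j)$. It is
multilinear, it depends only on the part of $\Pi$ of degree $n$, and for every vector $C_0$ we have
\begin{equation}\label{pol}
 \Pi^{\rm pol}(C_1,\dots,C_n)=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\,
 \Pi\Big(C_0+\sum_{j\in I}C_j\Big).
\end{equation}
Suppose that the restriction of $\Pi$ to a subspace contains, in some linear coordinates, a
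monomial of degree $n$ with all exponents less than $p$. Evaluating on basis vectors shows that
$\Pi^{\rm pol}$ is then nonzero on that subspace.

\section{Proofs}

\subsection{Higher obstructions}

Let $Y$ be admissible, and let $\E$ be a bundle on $Y$ such that $\E\otimes L$ has no cohomology for
$L\notin\Xi$. For such $L$ and points $x\ne y$, the {\em Szeg\H{o} kernel}
\[
 G_L(x,y):(\E\otimes L)_y\longrightarrow(\E\otimes L)_x
\]
sends $b$ to the value at $x$ of the unique section of $\E\otimes L(y)$ with principal part $b/z$,
where $z$ is a chosen parameter at $y$. It is functorial in $\E$, and is invertible when
$L(y-x)\notin\Xi$. By the residue theorem, its transpose is $-G_{L^{-1}}(y,x)$, formed for $\E^D$.

\begin{defn}
A {\em loop of length $s$} consists of distinct points $x_1,\dots,x_s$ of $Y$ and line bundles
$M_1,\dots,M_s\in J$ with trivialized product, such that $M_I:=\bigotimes_{i\in I}M_i\notin\Xi$ for
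every nonempty proper subset $I$ of $[s]:=\{1,\dots,s\}$.
\end{defn}

Given a loop, choose a parameter $z_i$ and a local generator $m_i$ of $M_i$ at $x_i$, and put
$\phi_i:=m_i/z_i$. For $\beta\in H^0(\E)$ set $\beta_\emptyset:=\beta$. For nonempty proper $I$,
let $\beta_I$ be the unique rational section of $\E\otimes M_I$ which has principal part
$\phi_i\beta_{I\setminus i}$ at $x_i$ for each $i\in I$, and no other poles. The principal parts
$\phi_i\beta_{[s]\setminus i}$ then define a class $\Psi(\beta)\in H^1(\E)$. Up to a scalar, the
linear map
\[
 \Psi:H^0(\E)\longrightarrow H^1(\E)
\]
depends only on the loop. Unwinding the recursion gives, for $\beta'\in H^0(\E^D)$,
\begin{equation}\label{orders}
 \langle\beta',\Psi\beta\rangle=\sum_{\pi\in S_s}\big\langle\beta'(x_{\pi(s)}),\,
 m_{\pi(s)}\,G\,m_{\pi(s-1)}\,G\cdots G\,m_{\pi(1)}\,\beta(x_{\pi(1)})\big\rangle,
\end{equation}
where the $j$-th kernel from the right is $G_{M_{\pi([j])}}(x_{\pi(j+1)},x_{\pi(j)})$.

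\begin{prop}\label{span}
There is an integer $s_0(Y)\ge4$ such that the following holds for all even $s\ge s_0(Y)$, as
$\Psi$ ranges over the maps attached to loops of length $s$.
\begin{enumerate}
\item For $\E=B_1$, the span of the maps $\Psi$ contains every symmetric map.
\item For $\E=\B$, if $\delta_Y=0$, the span contains every map that carries $H^0(B_1)$ into
$H^1(B_1)$ and induces symmetric maps $H^0(B_i)\to H^1(B_i)$ for $i=1,2$.
\end{enumerate}
\end{prop}

We first study products of kernels. Up to a scalar, $G_L(x,y)$ is a map $\E_y\to\E_x$. Let
$\A_n(x,y)$ be the span of the products
$G_{L_n}(x,y_{n-1})\cdots G_{L_2}(y_2,y_1)G_{L_1}(y_1,y)$ in which consecutive points are distinct.
Restricting the $y_j$ and $L_j$ to a dense open set of parameters does not change this span.
Since $z(y')G_L(y',y)$ specializes to the identity at $y'=y$, we have
$\A_n(x,y)\subset\A_{n+1}(x,y)$. Let $\A(x,y)$ be the union of these spaces. Each $\A_2(x,y)$
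contains an invertible map, so $\A(y,y)$ is a unital algebra.

\begin{lem}\label{sub}
Every $\A(y,y)$-stable subspace $U\subset\E_y$ is the fiber of a subbundle $\E'\subset\E$ with
$\chi(\E')=0$.
\end{lem}

\begin{proof}
The space $U_x:=\A(x,y)U$ has the same dimension as $U$, because $\A(x,y)$ and $\A(y,x)$ contain
invertible maps. Fix $L\notin\Xi$. The sections of $\E\otimes L(y)$ with principal part in $U/z$
determine a subbundle $\E'$ with $\E'_y=U$, and $\E'_x=U_x$ for almost all $x$. Since
$G_L(x',x)U_x\subset U_{x'}$, for almost all $x$ every simple principal part of $\E'\otimes L$ at $x$
comes from a section of $\E'\otimes L(x)$. By Serre duality, the classes of these principal parts
span $H^1(\E'\otimes L)$, so this group vanishes. So does
$H^0(\E'\otimes L)\subset H^0(\E\otimes L)$.
\end{proof}

\begin{lem}\label{burnside}
Let $\E=\B\oplus\B^D$, and write the elements of $\A_n(x,x')$ as pairs $(\G,\G^D)$. For all large
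$n$ and all $x,x'$:
\begin{enumerate}
\item every pair of maps $(B_i)_{x'}\to(B_i)_x$, $i=1,2$, is induced by an element of $\A_n(x,x')$;
\item $\A_n(x,x')$ contains $(\G,0)$ whenever $\G$ factors through a map $(B_2)_{x'}\to(B_1)_x$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $y$. The algebra $\A:=\A(y,y)$ equals $\A_n(y,y)$ for large $n$. Composing with invertible
elements of $\A_2(x,y)$ and $\A_2(y,x')$, we reduce to proving both assertions for $\A$.
By Lemma \ref{sub} and stability, the $\A$-modules $N_i:=(B_i)_y$ are simple. They have different
dimensions, so $\A$ surjects onto $\End(N_1)\times\End(N_2)$, which is (i).

As $\B^D$ is an extension of $B_1$ by $B_2$, the kernel of this surjection is a sub-bimodule of
$\Hom(N_2,N_1)\oplus\Hom(N_1,N_2)$. The two summands are non-isomorphic simple bimodules. If (ii)
failed, the kernel would therefore act as zero on $\B_y$, and $N_1$ would have an $\A$-stable
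complement. The subbundle given by Lemma \ref{sub} would inject into $B_2$ with the same rank and
Euler characteristic. It would split \eqref{ext}, contrary to Lemma \ref{nonsplit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{span}]
Let $\Psi_\pi$ be the map given by the term of \eqref{orders} indexed by $\pi$, and let $\Psi_0$ be
the sum of the terms for the identity and for the order-reversing permutation. We claim that a
linear functional $\lambda$ which kills every $\Psi$ also kills every $\Psi_0$.

Fix the points $x_i$, and use $L_j:=M_{[j]}$ for $1\le j<s$ as coordinates on $J^{s-1}$. Let
$\mathcal P$ be a Poincar\'e bundle on $Y\times J$ and
$\mathcal N_j:=\mathcal P_{x_{j+1}}\otimes\mathcal P_{x_j}^{-1}$. Each $\lambda(\Psi_\pi)$ is linear
in every $m_i$, so it is a rational section of $\boxtimes_j\mathcal N_j$. It is regular away from the
divisors $\{M_{\pi([j])}\in\Xi\}$. For large $m$ it follows that $\lambda(\Psi_0)$ lies in
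$\bigotimes_jH^0(J,\mathcal N_j(m\Xi))$. Each $\mathcal N_j$ is a nontrivial element of
$\Pic^0(J)$ and so has no sections. Hence restriction to the subscheme $T:=(m\Xi)^{s-1}$ is
injective on this tensor product. As $T$ is a complete intersection, it has no embedded points, and
it suffices to prove that $\lambda(\Psi_0)|_T$ vanishes at each generic point $\eta$ of $T$.

If a nonempty proper subset $I\subset[s]$ is neither an initial nor a final segment, then $M_I$ is
a product of at least two of the $L_j^{\pm1}$. If $Z,Z'$ are components of $\Xi$, then $Z+Z'=J$, for
otherwise the stabilizer of $Z$ would have codimension one, contrary to Lemma \ref{adm}. So $\eta$
does not lie on $\{M_I\in\Xi\}$ for such $I$. A proper initial segment and a proper final segment
are never nested. Hence, if $\pi$ is neither the identity nor order-reversing, there is a $j$ such
that neither $[j]$ nor its complement is among the sets $\pi([j'])$. Near $\eta$, the section
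$\lambda(\Psi_\pi)$ then has no pole along $\{L_j\in\Xi\}$, so for large $m$ it restricts to zero on
$T$. Since $\sum_\pi\lambda(\Psi_\pi)=0$, the claim follows.

It remains to find the span of the maps $\Psi_0$. Transposing the $s-1$ kernels in the reversed
term, and using that $s$ is even, we obtain
\[
 \langle\beta',\Psi_0\beta\rangle=\langle\beta'(x_s),\G\beta(x_1)\rangle-
 \langle\G^D\beta'(x_1),\beta(x_s)\rangle,
\]
where $\G$ and $\G^D$ are the product $G_{L_{s-1}}(x_s,x_{s-1})\cdots G_{L_1}(x_2,x_1)$ for $\E$ and
$\E^D$ respectively. By linearity we may take for $(\G,\G^D)$ any element of $\A_{s-1}(x_s,x_1)$.
Note that linear functionals of $\beta(x)$, with $x$ in any infinite set, span the dual of
$H^0(B_i)$.

As the pairing on $B_i$ is alternating, $\Psi_0$ induces on $H^0(B_i)$ the form
$\langle\beta'(x_s),\G\beta(x_1)\rangle+\langle\beta(x_s),\G\beta'(x_1)\rangle$. These forms are
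symmetric. For large $s$ and $p>2$, Lemma \ref{burnside} (i) shows that their linear combinations
give every pair of symmetric forms on $H^0(B_1)$ and $H^0(B_2)$. By Lemma \ref{burnside} (ii), the
span for $\E=\B$ also contains every map that factors through a map $H^0(B_2)\to H^1(B_1)$. Both
assertions follow.
\end{proof}

\subsection{Auxiliary cyclic covers}

We now realize the maps $\Psi$ as leading terms in \'etale towers.

\begin{prop}\label{aux}
Let $Y$ be admissible, let $\E$ be $B_1$ or $\B$, and let $n\ge1$ and $S\ge s\ge4$ be integers.
There exist a cyclic cover $Y'\to Y$ with group $\Delta$ of order prime to $p$, an $H$-tower over
$Y'$ that is Galois over $Y$ with group $H\rtimes\Delta$, and a decomposition
\[
 H=\bigoplus_{r\in\mathcal R}\bigoplus_{i=1}^sH_{r,i}
\]
into nonzero $\Delta$-stable summands, where $\mathcal R$ is a disjoint union of $n$ nonempty finite
sets called \emph{batches}, with the following properties.
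\begin{enumerate}
\item $\Delta$ acts trivially on $\D(Y')$ and on each $H^j(Y',B_i)$, so that these agree with the
corresponding groups for $Y$. Moreover $H^\Delta=0$.
\item Let $\I$ and $\I_{r,i}$ be the ideals of $W[\![H]\!]$ generated by the $h-1$ with $h$ in $H$
and $H_{r,i}$ respectively. Then $\I^\Delta\subset\sum_r\prod_i\I_{r,i}+\I^{S+1}$.
\item Let $Z$ be the layer with group $G:=H/pH$. For each $r$ there are
$u_{r,i}\in\Hom(H_{r,i},k)$ and a map $\Psi_r$ attached to a loop of length $s$, such that the
$\Psi_r$ in any one batch span the same space as all such maps, and such that the following holds.
If $R\Gamma(Z,\E)$ is represented by a square matrix $P$ over $k[G]$ with $\Delta$-invariant entries,
then the character
\[
 \prod\nolimits_i(1+\tau_iu_{r,i}):G\longrightarrow
 \big(k[\tau_1,\dots,\tau_s]/(\tau_1^2,\dots,\tau_s^2)\big)^\times
\]
carries $P$ to $\bar P+\tau_1\cdots\tau_sC$, where $C$ induces $\pm\Psi_r$ from $\ker\bar P=H^0(\E)$
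to $\coker\bar P=H^1(\E)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a finite nonempty list of loops whose maps $\Psi$ span the same space as all such maps, and
let $\mathcal R$ index $n$ copies of this list. Put
\[
 \mathcal W:=\Big\{w\in\ZZ^{\mathcal R\times[s]}:\ \sum\nolimits_iw_{r,i}=0\text{ for all }r\Big\}.
\]
Keep the points of the loops fixed and let their line bundles vary in the abelian variety
$\mathcal W\otimes J$. On a dense open subset $\mathcal U$ we still have loops, and every batch
still spans. Each $w\in\mathcal W$ defines a homomorphism $w:J\to\mathcal W\otimes J$.

\smallskip
{\em Step 1: the exponents.} The set of $w$ with $w(J)\cap\mathcal U=\emptyset$ has density zero in
$\mathcal W$. Indeed, let $\eta$ be a geometric generic point of $J$, and work over its residue
field. Every nonzero multiple of $\eta$ generates a Zariski dense subgroup of $J$. Among the
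irreducible closed sets $\mathcal Z$ for which $\{w:w(\eta)\in\mathcal Z\}$ has positive upper
density, take one of least dimension. For each basis vector $e$ of $\mathcal W$, the pigeonhole
principle gives $b\ne0$ such that $\mathcal Z\cap(\mathcal Z+b\,e(\eta))$ has the same property. By
minimality $\mathcal Z$ is stable under $b\,e(\eta)$, and hence under $e(J)$. Thus
$\mathcal Z=\mathcal W\otimes J$, as required.

Call an expression $\sum_l\pm p^{j_l}w_{r_l,i_l}$ a {\em short sum} if it has between $1$ and $S$
terms, if terms with the same index $(r,i)$ have the same sign, and if there is no $r$ for which all
of $(r,1),\dots,(r,s)$ occur. A short sum is a nonzero linear form on $\mathcal W$, and so are its
nonempty subsums. Suppose $|w_{r,i}|\le h$ for all $r,i$. In a minimal vanishing short sum,
consecutive exponents $j_l$ differ by at most $\log_p(Sh)$. Up to scaling there are
$O((\log h)^S)$ such forms, and each vanishes on a proportion $O(1/h)$ of these $w$. We may therefore
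fix $w\in\mathcal W$ such that $w^{-1}(\mathcal U)\ne\emptyset$ and no short sum vanishes.

Let $f$ be a large prime and $N:=(p^f-1)/(p-1)$. Modulo $N$, the exponents in a short sum matter only
modulo $f$, and after multiplying by a power of $p$ we may take them in $[0,f-f/S]$. The sum then
has absolute value less than $N$. So no short sum vanishes modulo $N$.

\smallskip
{\em Step 2: the cover.} We count torsion points as in \cite[\S4.3]{Raynaud1}. Let $g$ be the genus
of $Y$. A proper closed subset of $J$ contains $O(m^{2g-2})$ points of $J[m]$, as one sees by
intersecting it with pullbacks under $[m]$ of hyperplane sections through the origin. Hence the
proportion of $L\in J[N]$ for which $L^b\in\Theta$ for some $b\not\equiv0\bmod N$ is
\[
 O\Big(\sum_{m\mid N,\ m>1}\varphi(m)m^{-2}\Big)=O\Big(-1+\sum_{m\mid N}m^{-1}\Big).
\]
Every prime factor of $N$ exceeds $f$, so there are at most $f\log p/\log f$ of them, and
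$\sum_{m\mid N}m^{-1}\le(1+1/f)^{f\log p/\log f}$, which tends to $1$. For large $f$ we may thus
choose $L\in J[N]\cap w^{-1}(\mathcal U)$ with $L^b\notin\Theta$ for all $b\not\equiv0$. As $Y$ is
non-ordinary, $\Theta$ contains the origin, so $L$ has order $N$.

Let $Y'\to Y$ be the cyclic cover with structure sheaf $\bigoplus_{b\bmod N}L^b$. For
$b\not\equiv0$ the bundles $B_i\otimes L^b$ have no cohomology. Consequently Frobenius is bijective
on $\bigoplus_{b\not\equiv0}H^1(Y,L^b)$, and $\Delta$ acts trivially on $\D(Y')$. The maximal
abelian pro-$p$ quotient of $\pi_1(Y')$ is a free $\ZZ_p$-module, and its $k$-dual is the part of
$H^1(Y',\cO_{Y'})$ on which Frobenius is bijective. Let $H_{r,i}$ be its $\Delta$-isotypic summand
with
\[
 \Hom(H_{r,i},k)=\sum\nolimits_jH^1(Y,L^{p^jw_{r,i}}).
\]
Short sums with one or two terms do not vanish modulo $N$, so these summands are distinct and have
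no invariants. Their sum $H$ defines a tower that is Galois over $Y$, and the group splits as
$H\rtimes\Delta$ because $p\nmid N$. This proves (i).

For (ii), choose coordinates for each $W[\![H_{r,i}]\!]$ that lie in its augmentation ideal and are
eigenvectors for $\Delta$. By Step 1, every nonconstant invariant monomial of degree at most $S$
involves, for some $r$, a coordinate from each of $H_{r,1},\dots,H_{r,s}$.

\smallskip
{\em Step 3: the leading term.} Fix $r$, and let $\Psi_r$ be attached to the $r$-th loop, now with
$M_i=L^{w_{r,i}}$. The principal part $\phi_i$ defines a class
$u_{r,i}\in H^1(Y,M_i)\subset\Hom(H_{r,i},k)$. Let $A:=k[\tau_1,\dots,\tau_s]/(\tau_i^2)$. By (ii),
the character in (iii) carries $P$ to a matrix of the form $\bar P+\tau_1\cdots\tau_sC$. This matrix
represents $R\Gamma(Y',\E\otimes\mathcal L)$, where $\mathcal L$ is the line bundle on $Y'\otimes A$
attached to the character. So for $\beta\in H^0(\E)$, and any lift of $\beta$ modulo
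$\tau_1\cdots\tau_s$, the obstruction to lifting it to $A$ is the class of $C\beta$.

On the other hand, $\mathcal L$ is the tensor product of the first order deformations of $\cO_{Y'}$
with classes $u_{r,i}$, up to a sign convention. Thus a section of $\E\otimes\mathcal L$ is a rational
section of $\E\otimes A$ on $Y'$ that is regular away from the fibers over the $x_i$, and becomes
regular over $x_i$ on multiplication by $1-\tau_i\phi_i$. The sum
$\sum_{I\ne[s]}\beta_I\prod_{i\in I}\tau_i$ is such a section modulo $\tau_1\cdots\tau_s$, and its
obstruction is $\pm\Psi_r(\beta)$.
\end{proof}

\subsection{Jordan blocks of size one}

The use of $(p-1)$-st powers of determinants in the next proof is modelled on Fedder's criterion
\cite{Fedder}.

\begin{proof}[Proof of Theorem \ref{thmB}]
We will find an {\em admissible} solvable cover with nonzero $\delta$. By Lemma \ref{adm} there is an
admissible solvable cover $Y$, and we may assume $\delta_Y=0$. Let $\alpha:=h^0(Y,B_1)\ge1$. Apply
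Proposition \ref{aux} with $\E=\B$, $n=2\alpha p-1$, and $S=s\ge s_0(Y)$ even. We claim that
$\delta_Z\ne0$.

Each $R\Gamma(Z,B_i)$ is represented by a minimal two-term complex of projective
$k[G\rtimes\Delta]$-modules. The $G$-coinvariants of its terms are the $H^j(Y',B_i)$, on which
$\Delta$ acts trivially. So the terms are free of rank $\alpha$ over $k[G]$, with $\Delta$-invariant
bases that lift dual bases of $H^0(B_i)$ and $H^1(B_i)$. Let $P_i$ be the matrix of the
differential, and $Q$ a matrix representing the connecting morphism of \eqref{ext}. Then
$R\Gamma(Z,\B)$ is represented by
\[
 P=\begin{pmatrix}P_1&Q\\0&P_2\end{pmatrix},
\]
and $\delta_Z$ is the map $\ker P_2\to\coker P_1$ induced by $Q$. The entries of $P$ are
$\Delta$-invariant, and they lie in the augmentation ideal because $\delta_Y=0$. Consider the
homogeneous polynomial of degree $n$ on block triangular matrices given by
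\[
 \Pi(P):=(\det P_1)^{p-1}(\det P_2)^{p-1}\big(\adj(P_1)\,Q\,\adj(P_2)\big)_{1,\alpha}.
\]
As $G$ is elementary abelian, $(\det P_i)^p=0$ in $k[G]$. Hence the columns of
$(\det P_2)^{p-1}\adj(P_2)$ lie in $\ker P_2$, and the rows of $(\det P_1)^{p-1}\adj(P_1)$ kill the
image of $P_1$. It therefore suffices to prove that $\Pi(P)\ne0$.

Restrict $\Pi$ to the space of matrices over $k$ in which $P_1,P_2$ are symmetric and tridiagonal
and only the $(\alpha,1)$ entry of $Q$ is nonzero. There $\adj(P_i)_{1,\alpha}$ is, up to sign, the
product of the superdiagonal entries of $P_i$. So $\Pi$ contains the monomial in which the diagonal
entries have exponent $p-1$ and all the other variables have exponent $1$. By Proposition
\ref{span} (ii) and multilinearity, there are $r_1,\dots,r_n$, one from each batch, with
$\Pi^{\rm pol}(\Psi_{r_1},\dots,\Psi_{r_n})\ne0$.

Apply to $P$ the character $\prod_{j,i}(1+\tau_{j,i}u_{r_j,i})$, where the $ns$ variables
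$\tau_{j,i}$ have square zero. By Proposition \ref{aux} (ii) and (iii), the result is
$\sum_j\pm\Psi_{r_j}\prod_i\tau_{j,i}$ plus terms of degree greater than $s$. Hence $\Pi(P)$ is
carried to $\pm\Pi^{\rm pol}(\Psi_{r_1},\dots,\Psi_{r_n})\prod_{j,i}\tau_{j,i}$, which is nonzero.
\end{proof}

\subsection{Deforming the Dieudonn\'e module}

\begin{prop}\label{deform}
Let $Y$ be admissible, let $\Gamma$ be $0$ or $\ZZ_p$, and let $\ba$ be a structure matrix of a
$\Gamma$-tower over $Y$. Let $\Pi$ be a product of two minor functions, let $s\ge s_0(Y)$ be even, and
let $S\ge s$. Then some cyclic cover of $Y$ carries a $(\Gamma\times\ZZ_p^s)$-tower with a structure
matrix over $W[\![\Gamma]\!][\![T_1,\dots,T_s]\!]$ that is congruent to
\[
 \ba+T_1\cdots T_s\,\bc\quad\text{modulo }(T_1,\dots,T_s)^{S+1},
 \qquad\text{where }\ \Pi([\bc])\ne0.
\]
Here the $1+T_i$ are the standard generators of $\ZZ_p^s$.
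\end{prop}

\begin{proof}
Let $n$ be the degree of $\Pi$, and apply Proposition \ref{aux} with $\E=B_1$ and $n+1$ batches. As
$H^\Delta=0$, the $H$-tower and the pullback of the $\Gamma$-tower form a $(\Gamma\times H)$-tower
over $Y'$. The group $\Delta$ acts on its module $\M'$, commuting with $F$ and $V$. Let $\M$ be the
module of the given tower. The $\Delta$-invariant map $\M'/\I\M'\to\M$ is surjective, as
$p\nmid|\Delta|$. By Theorem \ref{free} and Proposition \ref{aux} (i), both sides are free of the
same rank, so it is an isomorphism. By averaging, lift $e_1,\dots,e_d,f_{d+1},\dots,f_{2d}$ to
$\Delta$-invariant elements of $\M'$. The resulting structure matrix $\ba'$ has invariant entries
and is congruent to $\ba$ modulo $\I$.

Reduce modulo $\I^{s+1}$ and the maximal ideal of $W[\![\Gamma]\!]$. By Proposition \ref{aux} (ii),
$\ba'-\ba$ becomes $\sum_r\bc_r$, where $\bc_r$ has entries in $\bigotimes_i(H_{r,i}\otimes k)$. We
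view $\bc_r$ as a multilinear function of $u=(u_i)\in\prod_i\Hom(H_{r,i},k)$, and call $u$
{\em rational} if the $u_i$ take values in $\FF_p$. The values at rational $u$ span all the values.

The complex $R\Gamma(Z,B_1)$ is the cone of Frobenius on $R\Gamma(Z,\cO_Z)$. Discarding
$H^0(Z,\cO_Z)$ and the part of $H^1(Z,\cO_Z)$ on which Frobenius is bijective, we find that it is
isomorphic in the derived category of $k[G]$-modules to $F:\mathcal H\to\sigma_*\mathcal H$, where
$\mathcal H:=\D(Z)/V\D(Z)$. It is therefore represented by the image of $\sigma^{-1}(\ba'_{11})$. Now
apply Propositions \ref{aux} (iii) and \ref{span} (i), and twist by $\sigma$. For suitable bases of
$\K$ and $\K'$, the forms $[\bc_r(u)]$ with $u$ rational and $r$ in any one batch span a space that
contains all symmetric matrices.

The top degree part of a minor function of size $m$ is nonzero on symmetric matrices: evaluate it on
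a sum of $m$ general symmetric matrices of rank one. In coordinates given by a basis of rank one
symmetric matrices, it has degree at most $1$ in each variable. So the top degree part of $\Pi$ is
nonzero and has degree at most $2<p$ in each variable, and $\Pi^{\rm pol}$ is nonzero on symmetric
matrices. Hence there are $r_1,\dots,r_n$ in distinct batches and rational $u^1,\dots,u^n$ with
$\Pi^{\rm pol}([\bc_{r_1}(u^1)],\dots,[\bc_{r_n}(u^n)])\ne0$. Take $r_0$ in the remaining batch and a
rational $u^0$ with all components nonzero. By \eqref{pol}, there is a set $I\subset\{0,\dots,n\}$
containing $0$ with $\Pi\big(\sum_{j\in I}[\bc_{r_j}(u^j)]\big)\ne0$.

For $j\in I$, map $H_{r_j,i}$ to the $i$-th factor of $\ZZ_p^s$ by a lift of $u^j_i$, and map the
other summands of $H$ to zero. This homomorphism is surjective because $0\in I$. By Proposition
\ref{aux} (ii), the corresponding quotient tower has the required structure matrix, with
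$\bar\bc=\sum_{j\in I}\bc_{r_j}(u^j)$.
\end{proof}

From now on we fix a rational number $0<\mu\le1/2$ and use the notation of \S\ref{slopes}.

\begin{prop}\label{criterion}
Let $Z$ be admissible, and let $\ba_1$ be the specialization of a structure matrix of a $\ZZ_p$-tower
over $Z$ at a character of finite order. Suppose that $R(\ba_1)$ has a $v_-$-elementary divisor
$\nu-m\eps$ with $m>0$ and $0<\nu\in\ZZ[1/p]$. Then $\mu$ occurs with arbitrarily large multiplicity
as a slope of solvable covers of $Z$.
\end{prop}

\begin{proof}
Let $\rho_i^\pm$ be the elementary divisors of $R(\ba_1)$. For $0<\nu'\in\ZZ[1/p]$, let $n(\nu')$ be
minus the coefficient of $\eps$ in $\sum_\pm\sum_i\min(\rho_i^\pm,\nu')$. Let $\zeta$ be a primitive
$p^e$-th root of unity, with $e$ so large that the given character takes values in $W[\zeta]$ and
$s:=\nu'(p-1)p^{e-1}$ is an even integer at least $s_0(Z)$. Then $t:=(\zeta-1)^s$ has valuation
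$\nu'$.

Apply Proposition \ref{deform} with $S=s$ to the product $\Pi_+\Pi_-$ given by Lemma \ref{perturb}.
Specialize at the given character and at $T_1=\dots=T_s=\zeta-1$. By Theorem \ref{free}, we obtain a
quotient of $\D(Z')$ for a solvable cover $Z'$ of $Z$. It has a structure matrix $\ba_1+t\bc'$ over
$W[\zeta]$ with $[\bc']=[\bc]$. By Lemmas \ref{mult} and \ref{perturb}, the slope $\mu$ has
multiplicity $n(\nu')$ in it over $W[\zeta][1/p]$, and so multiplicity $n(\nu')(p-1)p^{e-1}$ over
$W[1/p]$.

In particular $n(\nu')\ge0$ for every $\nu'$. Take $\nu'<\nu$ so close to $\nu$ that no
$\rho_i^\pm$ has real part in $[\nu',\nu)$. Then $n(\nu)-n(\nu')$ is the sum of the integers $b>0$
over all elementary divisors of the form $\nu-b\eps$. Hence $n(\nu)\ge m>0$, and we conclude by
letting $e$ grow.
\end{proof}

\subsection{Realizing a rational slope}

\begin{proof}[Proof of Theorem \ref{thmA}]
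The covers $Y'$ of Proposition \ref{aux} have $p$-rank at least $s$, which settles the slopes $0$ and
$1$. The slopes of a Jacobian are symmetric under $\mu\mapsto1-\mu$, so it remains to treat
$0<\mu\le1/2$. We will verify the hypothesis of Proposition \ref{criterion}.

Choose an integer $m$ with $m\ge2$ and $m\mu\in\ZZ$, and then $\nu_1\in\ZZ[1/p]$ with
\[
 \mu/2<\nu_1<\mu\qquad\text{and}\qquad\nu:=m\mu-(m-1)\nu_1<1.
\]
Note that $0<\nu\in\ZZ[1/p]$. By the proof of Theorem \ref{thmB}, there is an admissible solvable
cover $Y$ of $X$ with $\delta_Y\ne0$. Let $\ba$ be a structure matrix of $\D(Y)$, and put
$\alpha:=\dim\K$. On $\D(Y)/V\D(Y)$, the kernel of $F$ is $\sigma^{-1}(\K)$ and the image of $F$ is
the annihilator of $\K'$. So the pairing $(x,y)\mapsto x\,\sigma(y)$ on $\K\times\K'$ is nonzero.
Choose bases $(x_i)$ and $(y_j)$ in which its matrix is $Q:=\diag(1_r,0_{\alpha-r})$, with $r\ge1$.
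In these bases, let $\Pi(C)$ be the product of $\det C$ and the lower right minor of $C$ of size
$\alpha-r$. If $\Pi(C)\ne0$, then the upper left $r\times r$ block of $C^{-1}$ is invertible by
Jacobi's identity, and therefore
\begin{equation}\label{nonnil}
 (C^{-1}Q)\,\sigma(C^{-1}Q)\cdots\sigma^{m-1}(C^{-1}Q)\ne0.
\end{equation}

\smallskip
{\em Step 1: the curve $Z$.} Let $q=p^e$ be large. Choose an even integer $s'$ with
$ms'\le q<(m+1)s'$, and let $s_1$ be the even integer $\nu_1(p-1)p^{e-1}$. Apply Proposition
\ref{deform} to $Y$ and $\Pi$, with $\Gamma=0$, $s=s'+s_1$ and $S=2q$. Setting the first $s'$
variables equal to $T$ and the others equal to $T'$ gives a $\ZZ_p^2$-tower. Let $Z$ be its cyclic
layer of degree $q$ in the direction of $T$. This is an admissible solvable cover of $X$, and it
carries a $\ZZ_p$-tower in the direction of $T'$. The module of that tower is obtained by reducing
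modulo $(1+T)^q-1$, and it has bases $(T^je_i)$ and $(T^jf_i)$ with $0\le j<q$.

Let $\ba_1$ be the corresponding structure matrix at $T'=\zeta-1$, where $\zeta$ is a primitive
$q$-th root of unity. The element $t_1:=(\zeta-1)^{s_1}$ has valuation $\nu_1$. Modulo $p$ we have
$(1+T)^q-1\equiv T^q$ and $(\zeta-1)^q\equiv0$. Hence $R(\ba_1)$ is congruent modulo $p$ to the
matrix obtained by restriction of scalars from
\[
 R\big(\ba+t_1T^{s'}\bc(T)\big),\quad\text{a matrix over }\cO_-[T]/(T^q)\text{ with $T$ central}.
\]
As $\nu<1$, it suffices to show that this restriction of scalars has the elementary divisor
$\nu-m\eps$. In what follows, the value of a polynomial or matrix is the least $v_-$-value of its
coefficients.

\smallskip
{\em Step 2: removing the units.} Multiply on both sides by invertible matrices over $W$ that bring
\eqref{Rbar} to $\diag(1,0_\alpha)$, the last $\alpha$ rows and columns being lifts of the kernel
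vectors attached to the $x_i$ and $y_j$. The upper left block is then invertible, and the
off-diagonal blocks have value at least $\nu_1$. Each of $v(p)$, $v_-(V)=1-\mu+\eps$ and $2\nu_1$
exceeds $v_-(F)=\mu-\eps$. So eliminating the upper left block leaves the $\alpha\times\alpha$ matrix
\[
 QF-t_1T^{s'}C(T)+(\text{terms of value}>\mu-\eps),
\]
where $C(T)$ has entries in $W[\zeta][T]$ and $\overline{C(0)}=[\bc]$. In particular $C(T)$ is
invertible. Multiplying by $-C(T)^{-1}$, we obtain $t_1\big(T^{s'}-\bx(T)\big)$, where $\bx(T)$ has
value at least $\eta:=\mu-\nu_1-\eps>0$, and
\[
 \bx(0)=t_1^{-1}C(0)^{-1}QF+(\text{terms of value}>\eta).
\]
By \eqref{nonnil}, $\bx(0)^m$ has value exactly $m\eta$.

\smallskip
{\em Step 3: the next elementary divisor.} View $T^{s'}-\bx(T)$ as a block matrix over $\cO_-$ whose
row $j$ lists the coefficients of $T^j(T^{s'}-\bx(T))$, for $0\le j<q$. The submatrix with rows
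$j<q-s'$ and columns $j\ge s'$ is congruent to the identity modulo terms of value at least $\eta$.
Eliminate it, and expand its inverse as a geometric series. The entry of the remaining matrix in row
$j\ge q-s'$ and column $j'<s'$ is minus a sum of products of coefficients of $\bx(T)$. A product of
$l$ coefficients, of total degree $b$ in $T$, can contribute only if $j'=j+b-(l-1)s'$. This forces
$ls'>j\ge(m-1)s'$, and so $l\ge m$. Thus every entry has value at least $m\eta$.

For $j=q-s'$ and $j'=q-ms'$, the only contribution with $l=m$ is $\bx(0)^m$. So the least value of an
entry is exactly $m\eta$, and this is an elementary divisor. Restoring the factor $t_1$ gives the
elementary divisor
\[
 \nu_1+m\eta=\nu-m\eps.
\]
Proposition \ref{criterion} now completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
For each slope of $\mathscr G$, Theorem \ref{thmA} provides a solvable cover in whose Jacobian this
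slope has at least the multiplicity that it has in $\mathscr G$. Let $Y$ be a solvable Galois cover
dominating these finitely many covers. Their Jacobians are isogeny factors of $J_Y$, and the result
follows from the Dieudonn\'e--Manin classification.
\end{proof}

\end{document}
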